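\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm, amsmath, amssymb}
\usepackage{thmtools, thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\td}{\mathbf{td}}
\DeclareMathOperator{\lip}{\mathbf{lip}}
\DeclareMathOperator{\wcol}{wcol}
\DeclareMathOperator{\WR}{WReach}
\newcommand{\lpp}{$(\star)$}

\title{Long induced paths, towers,\\ and polynomial weak coloring numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which graph classes have polynomial weak coloring numbers. They are the classes of polynomial expansion that exclude short subdivisions of \emph{towers}, an explicit family of chordal graphs. Hence the counterexample of Grohe et al.\ (2018) to a question of Joret and Wood is essentially the only one. Equivalently, they are the classes whose shallow minors have treedepth polynomial in their depth and in the order of their longest induced path.

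We also prove that in every class excluding towers, a path of order $n$ forces an induced path of order $(\log n)^{\Omega(1)}$, and that the converse holds for a robust form of this property. Among the consequences:
\begin{itemize}
\item graphs of bounded degree with strongly sublinear separators have polynomial weak coloring numbers;
\item so do graphs of bounded clique number that exclude a biclique as an induced minor;
\item long paths force polylogarithmic induced paths in theta-free graphs of bounded clique number.
\end{itemize}
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper deals with two questions on sparse graphs that turn out to be governed by the same obstruction. The first asks how long an induced path can be found in a graph that has a long path. We say that a class $\G$ satisfies \lpp{} with bound $f$ if the following holds.
\begin{enumerate}
\item[\lpp] \textit{Each graph of $\G$ that contains a path of order $n$ contains an induced path of order at least $f(n)$.}
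\end{enumerate}
Galvin, Rival, and Sands \cite{GRS} showed that $f$ can be taken unbounded once some biclique is forbidden as a subgraph. Esperet, Lemoine, and Maffray \cite{ELM} conjectured that bounded degeneracy gives a \emph{polylogarithmic} bound, that is, $f(n)=(\log n)^{\Omega(1)}$. Hilaire and Raymond confirmed this in a wide setting.

\begin{theorem}[\cite{HR}]\label{th:hr}
For every $t$, the graphs with no subdivision of $K_t$ satisfy \lpp{} with a polylogarithmic bound.
\end{theorem}

They asked for the most general classes with such a bound. The conjecture itself was later refuted by Defrain and Raymond \cite{DR}, and the truth for degenerate graphs and for biclique-free graphs is now known to be $(\log\log n)^{1\pm o(1)}$ \cite{NO,HMST,CDR}. Duron, Esperet, and Raymond \cite{DER} studied the question for graphs that avoid an ordered pattern along the long path. They obtained the exponent $\Omega(1/(t\log^2 t))$ in Theorem~\ref{th:hr}.

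The second question concerns the \emph{weak coloring numbers} $\wcol_r$ of Kierstead and Yang \cite{KY}, defined in Section~\ref{sec:prelim}. They characterize bounded expansion \cite{Zhu}, and their growth in $r$ controls the running time of many algorithms on sparse graphs. A class $\G$ has \emph{polynomial weak coloring numbers} if there is a polynomial $p$ such that $\wcol_r(G)\le p(r)$ for all $G\in\G$ and $r\geq 1$. This is the case for graphs of bounded treewidth \cite{GKRSS}, for all proper minor-closed classes \cite{vdH} (see \cite{HLMR} for precise growth rates), and for some classes of geometric intersection graphs but not others \cite{DPUY}.

The two questions are related. Write $\lip(G)$ for the order of a longest induced path of $G$, and $\td(G)$ for its treedepth. Then $\td(G)=\wcol_{\lip(G)}(G)$, a fact used in \cite{BBP,HIM}. As a path of order $n$ has treedepth more than $\log n$, polynomial weak coloring numbers imply \lpp{} with a polylogarithmic bound.

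Polynomial weak coloring numbers also imply \emph{polynomial expansion}, meaning that the density of depth-$r$ minors is bounded by a polynomial in $r$. Joret and Wood asked whether the converse holds, for both weak and strong coloring numbers \cite[Problem~9]{ER}. Strong coloring numbers are the subject of the recent preprint \cite{SC}. For weak coloring numbers the answer is negative.

\begin{theorem}[\cite{GKRSS}]\label{th:gkrss}
Some class of polynomial expansion does not have polynomial weak coloring numbers.
\end{theorem}

We are not aware of any earlier characterization of the classes with polynomial weak coloring numbers.

\subsection{Our contribution}

Let $k\ge1$ and $m\ge2$. For integers $0\le i\le j$, say that $i$ \emph{covers} $j$ if, for some integer $p\ge0$, $m^p$ divides $i$ and $j<i+m^p$. The \emph{tower} $T_{k,m}$ is obtained from the complete binary tree with depths $0,\dots,m^k-1$ by joining each vertex of depth $i$ to all its proper descendants whose depth is covered by $i$. In other words, for every $p$ we cut the depths into consecutive \emph{$p$-blocks} of length $m^p$, and a vertex at the top of a block is adjacent to all its descendants in that block.

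Towers have treedepth at least $m^k$ and no induced path of order more than $4km$. They are a variant of the graphs behind Theorem~\ref{th:gkrss}, and similar graphs appear in \cite{ELM,HIM}. What is new here is that they are unavoidable.

A \emph{$(\le r)$-subdivision} of a graph is obtained by replacing its edges with internally disjoint paths of length at most $r$. We say that a class $\G$ \emph{excludes towers} if there is an integer $k$ such that, for every $r\ge2$, no graph of $\G$ contains a $(\le r)$-subdivision of $T_{k,r}$ as a subgraph. Our main result is the following.

\begin{restatable}{theorem}{mainthm}\label{th:main}
For every graph class $\G$ the following are equivalent.
\begin{enumerate}
\item[\textup{(1)}] $\G$ has polynomial weak coloring numbers.
\item[\textup{(2)}] There is a constant $c$ such that, for every $r\ge2$, every depth-$r$ minor $H$ of a graph of $\G$ satisfies $\td(H)\le (r\cdot\lip(H))^c$.
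\item[\textup{(3)}] $\G$ has polynomial expansion and excludes towers.
\end{enumerate}
\end{restatable}

Neither half of (3) implies the other, as shown by Theorem~\ref{th:gkrss} and by the class of cubic graphs. The hard implication, from (3) to (1), follows from a bound that holds for every graph. Below, $\nabla_r(G)$ is the maximum density of a depth-$r$ minor of $G$.

\begin{restatable}{theorem}{quantthm}\label{th:quant}
There is a constant $c$ such that, for all $k,r\ge1$ and $m\ge2$, every graph $G$ that contains no $(\le 2r)$-subdivision of $T_{k,m}$ satisfies
\[\wcol_r(G)\le (rm)^{ck}\cdot \max(2,\nabla_{2r}(G))^5 .\]
\end{restatable}

To prove it, we fix a probability distribution on the vertices and delete vertices in rounds, so that after $\ell$ rounds each ball of radius $r$ has probability at most $2^{-\ell}$. Sorting the vertices by round gives an order that is good on average, unless a random vertex sees deletions in many rounds. In that case what it sees forms one branch of a tower. As balls get lighter, other random vertices provide disjoint continuations, hence the other branches. Finally, a minimax argument turns the bound on average into a bound for every vertex.

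The same method gives a Ramsey-type theorem for induced paths, with no sparsity assumption.

\begin{theorem}\label{th:paths}
There is a constant $c$ such that, for all $k\ge1$ and $q\ge2$, every graph with a path of order at least $2^{q^{ck}}$ contains an induced path of order more than $q$ or a $(\le q)$-subdivision of $T_{k,q}$.
\end{theorem}

In both theorems the exponent must be at least linear in $k$. Indeed $T_{k,m}$ contains $K_{k+1}$, so its subdivisions do not occur in graphs of treewidth less than $k$. Such graphs can have $\wcol_r=\binom{r+k-1}{k-1}$ \cite{GKRSS}, and they can have a path of order $n$ and only induced paths of order $O_k((\log n)^{2/(k-1)})$ \cite{ELM}.

By Theorem~\ref{th:paths}, every class that excludes towers satisfies \lpp{} with a polylogarithmic bound. This condition is also necessary if we ask that the bound survive two simple operations. Let $H\boxtimes K_3$ be obtained from $H$ by replacing each vertex with a triangle and each edge with all nine edges between the two triangles.

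\begin{restatable}{corollary}{robustcor}\label{cor:robust}
For a class $\G$ and $r\ge2$, let $\G_r$ be the class of the graphs $H\boxtimes K_3$ such that some graph of $\G$ contains a $(\le r)$-subdivision of $H$. Then $\G$ excludes towers if and only if there is $d>0$ such that every $\G_r$ satisfies \lpp{} with bound $n\mapsto \frac1r(\log n)^d$.
\end{restatable}

\subsection{Consequences of our results}

\paragraph{Graphs excluding a topological minor.}
Graphs with no subdivision of $K_t$ exclude towers, with $k=t$. So Theorem~\ref{th:paths} implies Theorem~\ref{th:hr}, with exponent $\Omega(1/t)$. Together with Theorem~\ref{th:sep} below, Theorem~\ref{th:main} shows that the question of Joret and Wood has a positive answer for these graphs, and in particular for graphs of bounded degree.

\begin{corollary}
A class that excludes a topological minor has polynomial weak coloring numbers if and only if it has strongly sublinear separators.
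\end{corollary}

\paragraph{Graphs excluding an induced minor.}
An \emph{induced minor} is obtained by deleting vertices and contracting edges. Every proper minor-closed class is covered by the next statement, which also applies to classes with arbitrarily large clique minors.

\begin{corollary}\label{cor:im}
For every $t$, the graphs with no $K_t$ subgraph and no $K_{t,t}$ induced minor have polynomial weak coloring numbers. In particular they satisfy \lpp{} with a polylogarithmic bound.
\end{corollary}

\paragraph{Theta-free graphs.}
A \emph{theta} is a subdivision of $K_{2,3}$. A graph is \emph{theta-free} if it has no induced theta; graphs with no induced cycle of even length are examples.

\begin{corollary}\label{cor:theta}
For every $t$, the theta-free graphs with no $K_t$ subgraph satisfy \lpp{} with a polylogarithmic bound.
\end{corollary}

\subsection{Organization of the paper}
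Section~\ref{sec:prelim} collects definitions and basic facts. We describe the deletion process in Section~\ref{sec:strat} and extract towers from it in Section~\ref{sec:tower}. Theorems~\ref{th:main} and~\ref{th:quant} are proved in Section~\ref{sec:wcol}, and the results on induced paths in Section~\ref{sec:paths}. Section~\ref{sec:her} treats Corollaries~\ref{cor:im} and~\ref{cor:theta}, and Section~\ref{sec:op} lists some questions.

\section{Preliminaries}\label{sec:prelim}

All graphs are finite and simple, and $\log$ has base $2$. We write $|G|$ for the order of $G$. Its \emph{density} is $|E(G)|/|G|$. For a function $\mu$ on the vertices, $\mu(X)=\sum_{v\in X}\mu(v)$ is the \emph{weight} of the set $X$. Constants hidden in $O(\cdot)$ are absolute unless stated otherwise.

\paragraph{Shallow minors.}
A graph $H$ is a \emph{depth-$r$ minor} of $G$ if there are disjoint sets $C_u\subseteq V(G)$ for $u\in V(H)$, each inducing a graph of radius at most $r$, such that $G$ has an edge between $C_u$ and $C_v$ for every $uv\in E(H)$. This holds in particular if $G$ contains a $(\le 2r)$-subdivision of $H$.

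\begin{theorem}[\cite{PRS,DN}]\label{th:sep}
For a class $\G$ the following are equivalent:
\begin{itemize}
\item $\G$ has polynomial expansion;
\item the cliques that are depth-$r$ minors of graphs of $\G$ have order bounded by a polynomial in $r$;
\item $\G$ has \emph{strongly sublinear separators}: for some $c,\varepsilon>0$, every subgraph $H$ of a graph of $\G$ has a set of at most $c|H|^{1-\varepsilon}$ vertices whose deletion leaves only components of order at most $2|H|/3$.
\end{itemize}
\end{theorem}

\paragraph{Weak coloring numbers.}
Given a linear order $\prec$ on $V(G)$, let $\WR_r[\prec,v]$ be the set of vertices $u$ for which there is a path from $v$ to $u$, of length at most $r$, whose smallest vertex is $u$. Then
\[\wcol_r(G)=\min_{\prec}\ \max_{v\in V(G)}|\WR_r[\prec,v]|.\]
Without the restriction on the length, this formula defines the \emph{treedepth} $\td(G)$. Treedepth is minor-monotone, it is at least the density, and it equals $D$ for the complete binary tree with $D$ levels \cite{NO}.

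\begin{remark}\label{rem:td}
Every path can be shortened, within its own vertex set, to an induced path with the same ends. Hence $\td(G)=\wcol_r(G)$ for every $r\ge\lip(G)$. Likewise, if $G$ contains a subdivision of $H$, then it contains a $(\le\lip(G))$-subdivision of $H$.
\end{remark}

\begin{remark}\label{rem:minor}
If $H$ is a depth-$r$ minor of $G$, then $\wcol_s(H)\le\wcol_{(2r+1)s+2r}(G)$. Indeed, order each vertex $u$ of $H$ according to the smallest vertex $\min C_u$ of $C_u$. If $u$ is the smallest vertex of a path of length at most $s$ from $v$ to $u$, then $\min C_u$ is the smallest vertex of a path of length at most $2r(s+1)+s$ from $\min C_v$ to $\min C_u$.
\end{remark}

We need a crude general bound. Only its logarithm will enter our estimates.

\begin{theorem}[{\cite[Section~2 and Theorem~3.1]{GKRSS}}]\label{th:crude}
Let $r\ge1$ and $\delta\ge2$. If every graph that has a $(\le 2r)$-subdivision in $G$ has density at most $\delta$, then $\wcol_r(G)\le(6r\delta^3)^r$.
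\end{theorem}

\paragraph{Towers.}
Note that if $i$ covers $j$, then it covers every integer between $i$ and $j$.

\begin{lemma}\label{lem:tower}
Let $k\ge1$, $m\ge2$, and $T=T_{k,m}$.
\begin{enumerate}
\item[\textup{(a)}] $T$ is chordal, $\td(T)\ge m^k$, and $\lip(T)\le4km$.
\item[\textup{(b)}] $T\boxtimes K_3$ has a path of order at least $2^{m^k}$, and $\lip(T\boxtimes K_3)\le 4km$.
\item[\textup{(c)}] For $1\le j\le k$, $T$ has a clique of order $k-j+1$ whose vertices have at least $2^{m^j-1}$ common neighbors. In particular $T$ contains $K_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bound on $\td(T)$ comes from the binary tree. If two ancestors of a vertex $y$ are adjacent to $y$, then the depth of the higher one covers that of $y$, so they are adjacent to each other. Hence $T$ is chordal, and every induced path is the union of two descending paths with the same first vertex.

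We show by induction on $p$ that a descending induced path whose depths lie in one $p$-block has order at most $1+2p(m-1)$. This is clear for $p=0$. Let $p\geq 1$. If the path meets the top depth of the block, then its first vertex is adjacent to all others, so it has order at most $2$. Otherwise, it can only pass from one $(p-1)$-block to another through an edge of the tree. It then enters the new $(p-1)$-block at the top, and has at most two vertices there. So all $(p-1)$-blocks but the first one visited contribute at most $2(m-1)$ vertices in total, which completes the induction. Taking $p=k$ gives $\lip(T)\le 4km$.

(b) Start at a copy of the root, traverse the left subtree recursively, move to a second copy of the root, traverse the right subtree, and end at the third copy. This is a Hamiltonian path. An induced path of order at least $3$ uses at most one copy of each vertex, so (a) bounds its order.

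(c) For $j\le p\le k$ let $i_p=m^p+\dots+m^{k-1}$, so that $i_k=0$, and let $i^*=i_j+m^j-1$. Then $m^p$ divides $i_p$ and $i^*-i_p<m^p$, so $i_p$ covers $i^*$. A vertex $x$ of depth $i_j$ and its ancestors of depths $i_{j+1},\dots,i_k$ thus form a clique. They are all adjacent to the $2^{m^j-1}$ descendants of $x$ of depth $i^*$.
\end{proof}

\section{Making balls light}\label{sec:strat}

In this section we set up the deletion process. One round is described by the next lemma. An unweighted property of the same kind is shown to characterize polynomial expansion in \cite[Theorem~A.2]{SC}. We give a direct proof of the version that we need. Its second half is a sampling argument in the manner of Har-Peled and Quanrud \cite{HQ}.

\begin{lemma}\label{lem:cut}
Let $r\ge1$, let $G$ be a graph, and let $d\ge\max(1,\nabla_r(G))$. Let $\mu$ be a positive function on $V(G)$ and let $\theta>0$. There is a set $X\subseteq V(G)$ such that every ball of radius $r$ of $G-X$ has weight at most $\theta$, and
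\[|X|\le 3\cdot10^4\,r^2d^2\,\mu(A)/\theta,\]
where $A$ is the set of vertices at distance at most $r$ from $X$ in $G$.
\end{lemma}

\begin{proof}
Every vertex has a \emph{load}, initially $0$, and $X$ is always the set of vertices of load at least $1$. As long as $G-X$ has a ball of radius $r$ and weight more than $\theta$, we perform a step. At step $i$, let $U_i$ be such a ball and $x_i$ its \emph{center}. For $v\in U_i$, fix a path $P_i(v)$ of length at most $r$ from $x_i$ to $v$ in $G-X$. Let $p_i(v)=\mu(v)/\mu(U_i)$, and add $p_i(v)$ to the load of every vertex of $P_i(v)$. For $v\notin U_i$, let $p_i(v)=0$.

The center $x_i$ receives load $1$ and joins $X$. So the centers are distinct, the process stops after some number $n$ of steps, and $U_i\subseteq A$ for every $i$. A step adds at most $1$ to each load and nothing to the loads in $X$, so all loads stay below $2$. The total load is at most $(r+1)n$, hence $|X|\le 2rn$. Set
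\[\rho=\frac1{400rd}\qquad\text{and}\qquad h=\frac1{24r\rho^2}.\]
As $4rh\le3\cdot10^4r^2d^2$, it suffices to prove that $n\le 2h\mu(A)/\theta$. Suppose not. We will find a depth-$r$ minor of density more than $d$.

Let $\sigma(v)=\sum_i p_i(v)$, and call $v$ \emph{busy} if $\sigma(v)\ge h\mu(v)/\theta$. The function $\sigma$ has sum $n$ and vanishes outside $A$, so its sum over the busy vertices is at least $n/2$. For a busy vertex $v$ we have $p_i(v)\le\mu(v)/\theta\le\sigma(v)/h$ for every $i$. For $i\neq j$ and $v$ busy, let $\pi(i,j,v)=h\,p_i(v)p_j(v)/\sigma(v)$. Then
\begin{equation}\label{eq:pi}
\pi(i,j,v)\le p_i(v)\qquad\text{and}\qquad\sum_{j\ne i}\pi(i,j,v)\le h\,p_i(v).
\end{equation}
Moreover,
\[\sum_{v}\sum_{i<j}\pi(i,j,v)=\frac h2\sum_{v\text{ busy}}\Big(\sigma(v)-\sum_i\frac{p_i(v)^2}{\sigma(v)}\Big)\ge\frac h2\Big(1-\frac1h\Big)\frac n2\ge\frac{hn}8.\]

We make the following independent random choices. Each $i\in\{1,\dots,n\}$ is put in a set $I$ with probability $\rho$. Each pair $\{i,j\}$ selects at most one busy vertex, namely $v$ with probability $\pi(i,j,v)$; this is possible by \eqref{eq:pi}. If $i,j\in I$ and $\{i,j\}$ selects $v$, we call $(\{i,j\},v)$ a \emph{link}. Its \emph{halves} are $P_i(v)$, which \emph{belongs} to $i$, and $P_j(v)$, which belongs to $j$. The expected number of links is at least $\rho^2hn/8$. A link $(\{i,j\},v)$ is \emph{spoiled} if, for some $l\in I\setminus\{i,j\}$, one of its halves contains $x_l$ or meets a half that belongs to $l$.

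Condition on $(\{i,j\},v)$ being a link, and let $z$ be one of the at most $2r+1$ vertices of its halves. With probability at most $\rho$, we have $z=x_l$ for some $l\in I\setminus\{i,j\}$. Next, fix $l\notin\{i,j\}$ and $u$ with $z\in P_l(u)$. By \eqref{eq:pi}, the probability that $(\{l,l'\},u)$ is a link is at most $\rho^2hp_l(u)$ in total over all $l'\notin\{i,j\}$, and at most $2\rho\,p_l(u)$ in total over $l'\in\{i,j\}$. The sum of $p_l(u)$ over these pairs $(l,u)$ is at most the load of $z$, which is less than $2$. So the link is spoiled with probability at most
\[(2r+1)(\rho+2\rho^2h+4\rho)\le\tfrac14+15r\rho<\tfrac12.\]
The expected number of unspoiled links is therefore at least $\rho^2hn/16=n/(384r)$. This exceeds $d\rho n$, the expectation of $d|I|$. We fix an outcome with more than $d|I|$ unspoiled links.

We define sets $C_i$ for $i\in I$, in increasing order of $i$. The set $C_i$ consists of $x_i$ and, for each half that belongs to $i$, its longest initial segment from $x_i$ that avoids the earlier sets and the centers $x_l$ with $l\in I\setminus\{i\}$. These sets are disjoint and induce graphs of radius at most $r$. Let $(\{i,j\},v)$ be unspoiled. As $v$ is not in both $C_i$ and $C_j$, the segment taken from one half, say $P_i(v)$, stops before the end. The next vertex of this half lies in some $C_l$ with $l\neq i$, and $l=j$ because the link is unspoiled. So $G$ has an edge between $C_i$ and $C_j$. Distinct links concern distinct pairs, so $\nabla_r(G)>d$, a contradiction.
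\end{proof}

We now iterate. Fix $r\ge1$, a graph $G$, and a positive probability distribution $\mu$ on $V(G)$. Consider a function $\lambda\colon V(G)\to\N=\{0,1,\dots\}$, whose values we call \emph{levels}. We use the following notation:
\begin{itemize}
\item $X_\ell$ is the set of vertices of level $\ell$, and $G_\ell$ is the subgraph induced by the vertices of level at least $\ell$;
\item $B_\ell(v)$ is the ball of radius $r$ around $v$ in $G_\ell$, and is empty if $\lambda(v)<\ell$;
\item $\Lambda(v)$ is the set of integers $\ell$ such that $B_\ell(v)$ meets $X_\ell$.
\end{itemize}
Note that $z\in B_\ell(v)$ if and only if $v\in B_\ell(z)$. We call $\lambda$ an \emph{$(r,w)$-stratification} of $(G,\mu)$ if for every $\ell\in\N$:
\begin{enumerate}
\item[(S1)] $\mu(B_\ell(v))\le2^{-\ell}$ for every vertex $v$; and
\item[(S2)] $|X_\ell|\le w\,2^\ell\,\mu(\{v\mid \ell\in\Lambda(v)\})$.
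\end{enumerate}
Its \emph{height} is $S=\sum_v\mu(v)|\Lambda(v)|$. Dividing (S2) by $2^\ell$ and summing gives
\begin{equation}\label{eq:cap}
\sum_{x\in V(G)}2^{-\lambda(x)}\le wS.
\end{equation}

\begin{corollary}\label{cor:strat}
If $d\ge\max(1,\nabla_r(G))$, then $(G,\mu)$ has an $(r,\,6\cdot10^4r^2d^2)$-stratification.
\end{corollary}

\begin{proof}
Start with $G_0=G$. Let $X_\ell$ be given by Lemma~\ref{lem:cut} for $G_\ell$ and $\theta=2^{-\ell-1}$, and let $G_{\ell+1}=G_\ell-X_\ell$. The graph $G_\ell$ is empty as soon as $2^{-\ell}<\min\mu$, so every vertex gets a level.
\end{proof}

\begin{remark}\label{rem:avg}
Let $\prec$ sort the vertices by increasing level, with ties broken arbitrarily. If $x\in\WR_r[\prec,v]$, then $v\in B_{\lambda(x)}(x)$. By (S1) and \eqref{eq:cap},
\[\sum_v\mu(v)\,|\WR_r[\prec,v]|\le wS.\]
\end{remark}

\section{Towers in high stratifications}\label{sec:tower}

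This section is devoted to the following lemma, which is the core of the paper.

\begin{lemma}\label{lem:extract}
There is a constant $c$ such that the following holds for all $k,r\ge1$ and $m,w,E\ge2$. Let $G$ be a graph with $\wcol_{2r}(G)\le E$. If $(G,\mu)$ has an $(r,w)$-stratification of height
\[S\ge c\,r\,(4rm^2)^k\log(rwE),\]
then $G$ contains a $(\le2r)$-subdivision of $T_{k,m}$.
\end{lemma}

We fix these objects for the whole section and set
\begin{gather*}
D=m^k,\qquad M=2r\,4^D,\qquad \Gamma=32wr^2(4rm)^k(4E)^D,\\
g=\lceil2\log\Gamma\rceil,\qquad N_j=4rg(4rm)^j,\qquad N=N_k.
\end{gather*}
Every $(\le2r)$-subdivision of $T_{k,m}$ has at most $M$ vertices. Since $2^{g/2}\ge\Gamma$ and $2^{g/2}>g$, we have
\begin{equation}\label{eq:g}
2^g>g\Gamma=4wNE^DM.
\end{equation}
Also $g=O(D\log(rwE))$, so a suitable choice of $c$ ensures that $S\ge2N$.

\subsection{One branch}

A vertex $a$ is \emph{$t$-visible} from a vertex $v$ if there is a path of length at most $r$ from $v$ to $a$ whose vertices other than $a$ all have level at least $t$. These other vertices then lie in $B_t(v)$.

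Let $[s,t)$ be an interval of integers. A \emph{$j$-chain} of $v$ in $[s,t)$ is a sequence of vertices $a_0,\dots,a_{m^j-1}$ such that:
\begin{enumerate}
\item[(C1)] $s\le\lambda(a_0)$, $\ \lambda(a_i)+g\le\lambda(a_{i+1})$ for $0\le i<m^j-1$, and $\lambda(a_{m^j-1})+g\le t$;
\item[(C2)] whenever $i$ covers $i'$, the vertex $a_i$ is $(\lambda(a_{i'})+g)$-visible from $v$.
\end{enumerate}
Condition (C2) includes the case $i=i'$. We find chains by a recursion similar to the one used for bounded pathwidth in \cite{HR}: a short path that crosses many levels must jump over many of them at once.

\begin{lemma}\label{lem:chain}
If $[s,t)$ contains at least $N_j$ elements of $\Lambda(v)$, then $v$ has a $j$-chain in $[s,t)$.
\end{lemma}

\begin{proof}
We use induction on $j$. Let $\ell$ be the smallest element of $\Lambda(v)\cap[s,t)$, and let $Q$ be a path of length at most $r$ from $v$ to $X_\ell$ in $G_\ell$. The vertices of $Q$ have at most $r+1$ distinct levels, one of which is $\ell$. Removing these from $[\ell,t)$ leaves at most $r+1$ intervals. One of them, say $[s',t')$, contains at least $N_j/(r+1)-1\ge N_j/(2r)-1$ elements of $\Lambda(v)$.

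Let $a$ be the first vertex of $Q$, starting from $v$, whose level is less than $s'$. It exists because $\ell<s'$. No vertex of $Q$ has its level in $[s',t')$, so $a$ is $t'$-visible from $v$. Moreover $s\le\lambda(a)<s'$.

If $j=0$, then $t'-s'\ge2g-1\ge g$, and $a$ alone is a $0$-chain. If $j\ge1$, then $[s',t')$ contains at least $2mN_{j-1}-1\ge mN_{j-1}$ elements of $\Lambda(v)$. Split it into $m$ consecutive intervals with at least $N_{j-1}$ such elements each, and take a $(j-1)$-chain in each of them. Concatenate these chains and replace the very first vertex by $a$. Condition (C1) holds. Condition (C2) holds for $i=0$ because $a$ is $t'$-visible. An index $i$ with $0<i<m^j$ only covers indices of its own $(j-1)$-block, and it still covers them after the block is shifted to start at $0$. So for such $i$, condition (C2) is inherited from the $(j-1)$-chains.
\end{proof}

\begin{remark}\label{rem:join}
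Let $a_0,\dots,a_{D-1}$ be a $k$-chain of $v$, and let $i<i'$. The union of two paths from $v$ to $a_i$ and to $a_{i'}$ given by (C2) contains a path between $a_i$ and $a_{i'}$. Hence:
\begin{enumerate}
\item[(P1)] there is a path of length at most $2r$ from $a_i$ to $a_{i'}$ whose vertices other than $a_i$ lie in $B_{\lambda(a_i)+g}(v)$;
\item[(P2)] if $i$ covers $i'$, there is a path of length at most $2r$ from $a_i$ to $a_{i'}$ whose internal vertices lie in $B_{\lambda(a_{i'})+g}(v)$.
\end{enumerate}
For (P1) we use that the whole path to $a_{i'}$ lies in $G_{\lambda(a_{i'})}$, and that $\lambda(a_{i'})\ge\lambda(a_i)+g$.
\end{remark}

\subsection{Many branches}

For each vertex $v$, choose $\lfloor|\Lambda(v)|/N\rfloor$ disjoint intervals that contain $N$ elements of $\Lambda(v)$ each. In each of them, choose a $k$-chain $a_0,\dots,a_{D-1}$ of $v$ by Lemma~\ref{lem:chain}. We call $(v;a_0,\dots,a_{D-1})$ a \emph{sample} and give it weight $\mu(v)$. Its \emph{prefixes} are the sequences $(a_0,\dots,a_i)$ for $0\le i<D$. The total weight $\Omega$ of the samples satisfies $\Omega\ge S/N-1\ge S/(2N)$. By \eqref{eq:cap} and \eqref{eq:g},
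\begin{equation}\label{eq:budget}
E^DM\sum_{a\in V(G)}2^{-\lambda(a)-g}\le E^DM\,2^{-g}\cdot2wN\Omega<\Omega/2.
\end{equation}

\begin{remark}\label{rem:spread}
Let $a$ be a vertex and $Z$ a set of vertices. The samples $(v;a_0,\dots,a_{D-1})$ such that $a$ is one of the $a_i$ and $B_{\lambda(a)+g}(v)$ meets $Z$ have total weight at most $|Z|\,2^{-\lambda(a)-g}$. Indeed, these samples have distinct vertices $v$, because the chains of a given $v$ use disjoint intervals of levels. Each such $v$ lies in $B_{\lambda(a)+g}(z)$ for some $z\in Z$, so (S1) applies.
\end{remark}

\begin{lemma}\label{lem:family}
There is a nonempty family $\mathcal F$ of samples with the following property. For every prefix $(a_0,\dots,a_i)$ of a sample of $\mathcal F$ and every set $Z$ of at most $M$ vertices, some sample $(v;a_0,\dots,a_i,\dots)$ of $\mathcal F$ with this prefix satisfies $B_{\lambda(a_i)+g}(v)\cap Z=\emptyset$.
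\end{lemma}

\begin{proof}
We first discard some samples so that few distinct prefixes remain. Fix an order $\prec$ that witnesses $\wcol_{2r}(G)\le E$, and write $R(a)=\WR_{2r}[\prec,a]$. A sample $(v;a_0,\dots,a_{D-1})$ is \emph{bad} if $B_{\lambda(a_i)+g}(v)$ meets $R(a_i)$ for some $i$, and \emph{good} otherwise. We apply Remark~\ref{rem:spread} to each vertex $a$ with $Z=R(a)$. By \eqref{eq:budget}, the bad samples have total weight less than $\Omega/2$.

Consider a good sample, indices $i<i'$, and the path given by (P1). Its $\prec$-smallest vertex belongs to both $R(a_i)$ and $R(a_{i'})$. As the sample is good, this vertex is not in $B_{\lambda(a_i)+g}(v)$, so it is $a_i$. Thus $a_i\in R(a_{i'})$. It follows that, for each vertex $a$, at most $1+E+\dots+E^{D-1}\le E^D$ distinct prefixes of good samples end with $a$.

Start with the family of good samples and repeat the following as long as possible. If a prefix of a remaining sample ends with a vertex $a$, and the remaining samples with this prefix have total weight at most $M\,2^{-\lambda(a)-g}$, remove all of them. Each prefix is used at most once, so by \eqref{eq:budget} the weight removed is less than $\Omega/2$. Hence the final family $\mathcal F$ is not empty. For every prefix $(a_0,\dots,a_i)$ that occurs in $\mathcal F$, the samples of $\mathcal F$ with this prefix weigh more than $M\,2^{-\lambda(a_i)-g}$. By Remark~\ref{rem:spread}, one of them is as required.
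\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
We embed the vertices of $T_{k,m}$ one at a time, in order of depth, together with their edges to their ancestors. Let $\varphi(x)$ denote the image of $x$. We maintain that the images of the vertices on the tree path from the root to $x$ form a prefix of a sample of $\mathcal F$, called the prefix of $x$. At every moment, $Z$ is the set of vertices of $G$ used so far, so $|Z|\le M$. The root is mapped to the vertex $a_0$ of any sample of $\mathcal F$.

Let $y$ be the next vertex, and let its parent $x$ have depth $i$. We apply Lemma~\ref{lem:family} to the prefix of $x$ and to $Z$, and we set $\varphi(y)=a_{i+1}$ for the sample obtained. By (P1), there is a path of length at most $2r$ from $\varphi(x)$ to $\varphi(y)$ that meets $Z$ only in $\varphi(x)$. We use it for the edge $xy$.

Let $x'\ne x$ be another ancestor of $y$ adjacent to $y$. Its depth covers $i+1$. We apply Lemma~\ref{lem:family} to the prefix of $y$ and to the current set $Z$. By (P2), there is a path of length at most $2r$ from $\varphi(x')$ to $\varphi(y)$ with no internal vertex in $Z$. We use it for the edge $x'y$, and we repeat this for each such $x'$. In the end we obtain a $(\le2r)$-subdivision of $T_{k,m}$.
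\end{proof}

\section{Polynomial weak coloring numbers}\label{sec:wcol}

Remark~\ref{rem:avg} and Lemma~\ref{lem:extract} give, for each distribution $\mu$, an order that is good on average. We now produce one order that is good for every vertex.

\subsection{From the average to the maximum}

The last step of the next proof is modeled on the ``eating'' procedures of random assignment \cite{BM}.

\begin{lemma}\label{lem:round}
Let $r\ge1$ and let $G$ be a graph. Suppose that for every positive probability distribution $\mu$ on $V(G)$ there is an order $\prec$ with $\sum_v\mu(v)|\WR_r[\prec,v]|\le K$. Then $\wcol_r(G)\le(r+1)^2K^2$.
\end{lemma}

\begin{proof}
As there are finitely many orders, the hypothesis extends by continuity to all distributions. By the minimax theorem, there is a random order $\prec$ such that $|\WR_r[\prec,v]|$ has expectation at most $K$ for every $v$. Let $W(v)$ be the set of vertices that belong to $\WR_r[\prec,v]$ with probability at least $1/(r+1)$. Then $|W(v)|\le\kappa$, where $\kappa=(r+1)K$. On a path of length at most $r$, some vertex is the smallest with probability at least $1/(r+1)$. Hence
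\begin{equation}\label{eq:hit}
\text{every path of length at most $r$ from $u$ to $v$ meets $W(u)\cap W(v)$.}
\end{equation}

Let $H$ be a nonempty induced subgraph of $G$, and let $B_H(v)$ be the ball of radius $r$ around $v$ in $H$. We claim that there is a probability distribution $\nu$ on $V(H)$, extended by $0$ outside $H$, such that
\begin{equation}\label{eq:nu}
\nu(B_H(v))\le\kappa\,\nu(W(v))\qquad\text{for every }v\in V(H).
\end{equation}
By the minimax theorem again, it suffices to find, for each distribution $\eta$ on $V(H)$, a vertex $y\in V(H)$ with $\eta(B_H(y))\le\kappa\,\eta(\{v\mid y\in W(v)\})$. Choose $x\in V(H)$ with $\eta(B_H(x))$ maximum. By \eqref{eq:hit}, for each $v\in B_H(x)$ the set $W(v)$ meets $W(x)\cap V(H)$. So some $y\in W(x)\cap V(H)$ satisfies
\[\eta(\{v\mid y\in W(v)\})\ge\eta(B_H(x))/\kappa\ge\eta(B_H(y))/\kappa,\]
which proves the claim.

We now build an order $\prec'$, from the smallest vertex to the largest. Each vertex starts with one unit of \emph{stock}. At each step, let $H$ be induced by the vertices not yet ordered, and let $\nu$ be given by \eqref{eq:nu}. We subtract $\tau\nu(x)$ from the stock of each $x\in V(H)$, where $\tau\ge0$ is as large as possible without making a stock negative. We then append to the order one vertex of $H$ whose stock is $0$.

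Fix $v$, and let $x\in\WR_r[\prec',v]$. At every step up to and including the one where $x$ is appended, $v$ is in $H$ and $x$ is in $B_H(v)$. During these steps $x$ loses its whole unit of stock. Summing over the steps at which $v\in V(H)$, we get
\[|\WR_r[\prec',v]|\le\sum\tau\,\nu(B_H(v))\le\kappa\sum\tau\,\nu(W(v))\le\kappa\,|W(v)|\le\kappa^2.\]
The third inequality holds because no vertex loses more than one unit in total.
\end{proof}

\subsection{Combining the ingredients}

We can now prove our two theorems on weak coloring numbers, which we recall.

\quantthm*

\begin{proof}
Let $d=\max(2,\nabla_{2r}(G))$, $w=6\cdot10^4r^2d^2$, and $E=(12rd^3)^{2r}$. By Theorem~\ref{th:crude}, $\wcol_{2r}(G)\le E$. Let $\mu$ be a positive probability distribution on $V(G)$. By Corollary~\ref{cor:strat}, $(G,\mu)$ has an $(r,w)$-stratification. Since $\log(rwE)=O(r\log(rd))$, Lemma~\ref{lem:extract} shows that its height is at most $(rm)^{O(k)}\log d$. By Remark~\ref{rem:avg}, the hypothesis of Lemma~\ref{lem:round} holds with $K=(rm)^{O(k)}d^2\log d$. Therefore $\wcol_r(G)\le(rm)^{O(k)}d^4\log^2d\le(rm)^{O(k)}d^5$.
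\end{proof}

\mainthm*

\begin{proof}
Assume (1), and let $H$ be a depth-$r$ minor of $G\in\G$. By Remarks~\ref{rem:td} and~\ref{rem:minor},
\[\td(H)=\wcol_{\lip(H)}(H)\le\wcol_{(2r+1)\lip(H)+2r}(G).\]
This is bounded by a polynomial in $r\cdot\lip(H)$, which gives (2).

Assume (2). A clique that is a depth-$r$ minor of a graph of $\G$ has order at most $(2r)^c$, so $\G$ has polynomial expansion by Theorem~\ref{th:sep}. If a graph of $\G$ contains a $(\le r)$-subdivision of $T_{k,r}$, then $r^k\le(4kr^2)^c$ by Lemma~\ref{lem:tower}(a). When $k$ is large enough in terms of $c$, this fails for every $r\ge2$. So $\G$ excludes towers, and (3) holds.

Finally, (3) implies (1) by Theorem~\ref{th:quant} with $m=2r$.
\end{proof}

\section{Induced paths in graphs with no tower}\label{sec:paths}

In this section the expansion is no longer polynomial. This does no harm, because Lemma~\ref{lem:extract} depends only logarithmically on $w$ and $E$, and a long path forces every stratification to be high. We prove the following statement. Its case $\Delta=2$ implies Theorem~\ref{th:paths}, by Remark~\ref{rem:td}.

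\begin{theorem}\label{th:trees}
There is a constant $c$ such that the following holds for all $k\ge1$ and $q,\Delta\ge2$. Let $G$ be a graph with $\lip(G)\le q$ that contains no subdivision of $T_{k,q}$. If $G$ has a connected subgraph of order $n$ and maximum degree at most $\Delta$, then $\log n<q^{ck}\log\Delta$.
\end{theorem}

\begin{proof}
Let $P$ be this subgraph. Passing to an induced subgraph, we may assume that $V(P)=V(G)$. Let $t=2^{q^k}$. As $|T_{k,q}|<t$, the graph $G$ contains no subdivision of $K_t$. Graphs with no subdivision of $K_t$ have density $O(t^2)$ \cite{BT,KS}, and this applies to every graph that has a subdivision in $G$. By Theorem~\ref{th:crude} and Remark~\ref{rem:td}, we get $\td(G)=\wcol_q(G)\le E$ for some $E\geq 2$ with $\log E=O(q^{k+1})$. In particular $\wcol_{2q}(G)\le E$ and $\nabla_q(G)\le E$.

Let $\mu$ be uniform. By Corollary~\ref{cor:strat}, $(G,\mu)$ has a $(q,w)$-stratification with $\log w=O(q^{k+1})$. By Lemma~\ref{lem:extract} with $r=m=q$, its height $S$ is at most $q^{O(k)}$. Since $\lip(G)\le q$, the ball $B_\ell(v)$ is the whole component of $v$ in $G_\ell$.

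Let $h=\lceil\log(4w\Delta)\rceil$, and let $\ell\in\N$ satisfy $\ell+h\le\log n$. By (S2), the set $Y$ of vertices of level less than $\ell$ has size at most $w(2^\ell-1)\le n/4$. The graph $P-Y$ has at most $\Delta|Y|+1\le\Delta w2^\ell$ components. Those of order at most $2^{-\ell-h}n$ contain at most $n/4$ vertices in total. So at least $n/2$ vertices $v$ satisfy $\mu(B_\ell(v))>2^{-\ell-h}$.

For such a vertex $v$, let $j$ be the smallest level in $B_\ell(v)$. Then $B_j(v)=B_\ell(v)$. Thus $j\in\Lambda(v)$, and $j<\ell+h$ by (S1). So $\Lambda(v)$ meets $[\ell,\ell+h)$ for at least half of the vertices $v$. Summing over $\ell=0,h,2h,\dots$ gives $S\ge\frac12\lfloor(\log n)/h\rfloor$. Hence $\log n<(2S+1)h\le q^{O(k)}\log\Delta$.
\end{proof}

\robustcor*

\begin{proof}
Suppose that $\G$ excludes towers, as witnessed by $k$. Let $H\boxtimes K_3\in\G_r$ have a path of order $n$, and let $q=r\cdot\lip(H)$. The graph $H$ contains no subdivision of $T_{k,q}$. Otherwise it would contain a $(\le\lip(H))$-subdivision of it by Remark~\ref{rem:td}, and some graph of $\G$ would contain a $(\le q)$-subdivision of it. The path projects onto a connected subgraph of $H$ of order at least $n/3$ and maximum degree at most $6$. By Theorem~\ref{th:trees}, $\log n\le q^{O(k)}$. So $\lip(H\boxtimes K_3)\ge q/r\ge\frac1r(\log n)^{\Omega(1/k)}$.

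Conversely, suppose that $d$ exists. If a graph of $\G$ contains a $(\le r)$-subdivision of $T_{k,r}$, then $4kr\ge r^{kd-1}$ by Lemma~\ref{lem:tower}(b). When $k$ is large enough, this fails for every $r\ge2$.
\end{proof}

\section{Hereditary classes that exclude towers}\label{sec:her}

A \emph{$t$-trellis} in a graph consists of $t$ pairwise nonadjacent vertices and $t$ disjoint connected sets of other vertices, with no edge between any two of these sets, such that each of the $t$ vertices has a neighbor in each of the $t$ sets.

\begin{lemma}\label{lem:trellis}
For every $t$, the class of graphs with no $K_t$ subgraph and no $t$-trellis excludes towers. Moreover, for some $s$, these graphs have no $K_{s,s}$ subgraph.
\end{lemma}

\begin{proof}
Let $G$ be such a graph. By Ramsey's theorem, there is $s=s(t)$ such that any $s$ vertices of $G$ include $t$ pairwise nonadjacent ones. An induced $K_{t,t}$ is a $t$-trellis, so $G$ has no $K_{s,s}$ subgraph. By \cite{KST}, there is $c_s\ge1$ such that any $n$ vertices of $G$ span at most $c_sn^{2-1/s}$ edges.

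Let $k\ge s$ and $r\ge2$, and suppose that $G$ contains a $(\le r)$-subdivision of $T_{2k,r}$. By Lemma~\ref{lem:tower}(c), it contains a $(\le r)$-subdivision of $K_{s,M}$, where $M=2^{r^k-1}$. Among the $s$ vertices of the first side, choose a set $U$ of $t$ pairwise nonadjacent ones. For each vertex $y$ of the second side, let $C_y$ consist of $y$ and the internal vertices of its $t$ paths to $U$. The $M$ sets $C_y$ are disjoint and connected, they have size at most $tr$, and each of them contains a neighbor of every vertex of $U$.

At most $c_s(tr)^2M^{2-1/s}$ pairs of these sets are joined by an edge. By Tur\'an's theorem, we can choose at least $M^{1/s}/(3c_st^2r^2)$ of them with no edge between any two. When $k$ is large enough in terms of $t$, this number is at least $t$ for every $r\ge2$. We then obtain a $t$-trellis, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:im}]
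A $t$-trellis yields a $K_{t,t}$ induced minor. By Lemma~\ref{lem:trellis}, the class excludes towers and excludes some $K_{s,s}$ as a subgraph. K\"uhn and Osthus \cite{KO} proved that graphs with no $K_{s,s}$ subgraph and no induced subdivision of a fixed graph have bounded density. Korhonen and Lokshtanov \cite{KL} proved that graphs with $e$ edges that exclude a fixed graph $H$ as an induced minor have balanced separators of size $O_H(\sqrt e)$. Our class is hereditary, so these two results show that it has strongly sublinear separators. It thus has polynomial expansion by Theorem~\ref{th:sep}, and Theorem~\ref{th:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:theta}]
We may assume that $t\ge3$. In a $t$-trellis, join two of the $t$ vertices by a shortest path through each of three of the sets. These three paths form an induced theta. So the class excludes towers by Lemma~\ref{lem:trellis}, and Theorem~\ref{th:paths} applies.
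\end{proof}

\section{Open problems}\label{sec:op}

Corollary~\ref{cor:robust} settles the question of Hilaire and Raymond only for a robust form of \lpp{}. A particular class may fail to exclude towers and still have long induced paths. For instance, the graphs in which every edge has been subdivided once satisfy \lpp{} with a linear bound. A natural next step is to decide for which graphs $H$ the $K_{s,s}$-subgraph-free graphs with no $H$ induced minor have a polylogarithmic bound. By Corollary~\ref{cor:im}, this is the case when $H$ is a biclique.

We also made no attempt to optimize exponents. The table below compares the bounds for graphs of treewidth less than $k$, which contain no subdivision of any $T_{k,m}$, with our bounds for all classes that exclude towers with parameter $k$. In the last entry, $\nabla$ stands for $\max(2,\nabla_{2r})$.

\begin{center}
\begin{tabular}{lll}
 & treewidth less than $k$ & towers excluded\\
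\hline
bound in \lpp{} & $O_k\big((\log n)^{2/(k-1)}\big)$ \cite{ELM} & at least $(\log n)^{\Omega(1/k)}$\\[0.4em]
largest $\wcol_r$ & $\binom{r+k-1}{k-1}$ \cite{GKRSS} & at most $(2r)^{O(k)}\,\nabla^{5}$
\end{tabular}
\end{center}

It would be interesting to find the best constants in the right-hand column. In particular, can the exponent of $r$ be lowered to $k+O(1)$, at the cost of a larger constant power of $\nabla$?

\end{document}
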